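\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newcommand{\normal}{\trianglelefteq}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inv}{\operatorname{inv}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title{Uniform Upper Bounds toward the Weak Form of Malle's Conjecture}
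\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a number field and $G\subset S_n$ a transitive group. We prove unconditionally that $K$ has $O(X^{1/a(G)+\delta+\epsilon})$ $G$-extensions with discriminant of norm at most $X$, where $1/a(G)$ is the exponent predicted by Malle. One may take $\delta=1/2$ for every solvable $G$. For every $G$, solvable or not, one may take $\delta=C(\beta+\sqrt\beta)$, where $\beta=(\log|G|)/n$ and $C$ is absolute. In particular, the exponent tends to zero along any sequence of groups with $|G|=e^{o(n)}$. The second bound rests on an inductive theorem in the style of Alberts in which the normal subgroup is arbitrary and no class group appears.
\end{abstract}

\section{Introduction}

Fix a number field $K$ and a transitive subgroup $G\subset S_n$ with $n\ge2$. Let $N(K,G;X)$ count the degree $n$ extensions of $K$ inside $\overline K$ which have Galois group $G$ and relative discriminant of norm at most $X$. For a permutation $g$, let $\ind(g)$ be $n$ minus the number of orbits of $g$. For a nontrivial subgroup $N\subset S_n$, let $a(N)$ be the least index of a nonidentity element of $N$. We study the upper bound in the weak form of Malle's conjecture \cite{malle}.

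\begin{conjecture}\label{conj}
For every $\epsilon>0$ we have $N(K,G;X)\ll X^{1/a(G)+\epsilon}$.
\end{conjecture}

Given an abelian normal subgroup $N\normal G$, the main theorem of Alberts \cite{alberts} bounds $N(K,G;X)$ in terms of $X^{1/a(N)}$ and the sum of
\[
\big|\Hom\big(\Cl(L^{C_G(N)/N}),N\big)\big|
\]
over $G/N$-extensions $L/K$. It implies Conjecture \ref{conj} for nilpotent groups, and for all solvable groups under the $\ell$-torsion conjecture. Unconditionally, each noncentral step of the induction costs a power of a class number. These costs accumulate, and an exponent of $77$ is reported already in degree $8$.

The following unconditional results for large classes of groups have appeared since.
\begin{itemize}
\item Lemke Oliver--Thorne \cite{LOT}, building on \cite{EV,couveignes}, obtain the exponent $O((\log n)^2)$ for every $G$.
\item Lemke Oliver \cite{LO} obtains the exponent $14$ for all solvable groups. He also obtains $O(\log n)$ for primitive groups other than $A_n$ and $S_n$, and a bounded exponent when the alternating composition factors have bounded degree and the classical ones have bounded rank.
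\item For groups in the regular representation, Lemke Oliver \cite{LOgalois} obtains the exponent $O(|G|^{-1/2})$.
\item Alberts--Lemke Oliver--Wang--Wood \cite{ALOWW} and Alberts--Bucur \cite{AB} sharpen the inductive method and prove many asymptotic formulas. Their general theorems take bounds for class group torsion, or for unramified cohomology, as input.
\end{itemize}

Our main result bounds the gap between the true exponent and Malle's exponent, with no dependence on the length of a normal series. Put
\[
\beta(G)=\frac{\log|G|}{n}\,.
\]

\begin{theorem}\label{thm:intro}
Let $K$ be a number field and $G\subset S_n$ a transitive subgroup.
\begin{enumerate}
\item[(a)] If $G$ is solvable, then for every $\epsilon>0$
\[
N(K,G;X)\ll X^{\frac1{a(G)}+\frac12+\epsilon}\,.
\]
\item[(b)] There is an absolute constant $C$ such that, for every $G$,
\[
N(K,G;X)\ll X^{C\left(\beta(G)+\sqrt{\beta(G)}\right)}\,.
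\]
\end{enumerate}
\end{theorem}

The term $1/a(G)$ is absent from (b) only because $1/a(G)\le3\beta(G)$. Both parts follow from bounds for the number of fields with one \emph{given} discriminant. For (a) we show that there are $O(D^{1/2+\epsilon})$ solvable fields of any fixed degree with discriminant $D$. Kl\"uners \cite{kluners} proved this for quartic $S_4$-fields over $\Q$.

Part (b) comes from a counterpart of Alberts's theorem in which $N$ need not be abelian and the class group is replaced by an explicit power of $X$. Write $g^N$ for the set of conjugates of $g$ under $N$, and put
\begin{equation}\label{eq:gamma}
\gamma_0(N)=\frac{\log(2|N|)}{n}\,,\qquad
\gamma(N)=\max\left\{\gamma_0(N),\ \max_{g\in G-\{1\}}\frac{\log(2|g^N|)}{\ind(g)}\right\}.
\end{equation}

\begin{theorem}\label{thm:inductive}
Let $N\normal G$ be any nontrivial normal subgroup and $\gamma=\gamma(N)$. Then for every $\epsilon>0$
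\[
N(K,G;X)\ll X^{14\sqrt\gamma+420\gamma+\epsilon}\sum_{\overline\pi}\left(\frac{X}{\Nm\overline{\disc}(\overline\pi)}\right)^{1/a(N)}.
\]
The sum is over the surjections $\overline\pi:G_K\to G/N$ which lift to $G$ and have $\Nm\overline{\disc}(\overline\pi)\le X$.
\end{theorem}

Here $G_K$ is the absolute Galois group. As in \cite{alberts}, the exponent of a prime in $\overline{\disc}(\overline\pi)$ is the least discriminant exponent of a local lift of $\overline\pi$.

The use of polynomial invariants of several small algebraic integers to count fields is due to Ellenberg--Venkatesh \cite{EV}, and was developed in \cite{dummit,couveignes,LOT,LO}. Those papers count the possible values of the invariants. We instead evaluate all $N$-invariants up to a large degree at points taken from many different fields, and estimate the resulting determinant. This is the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}, with weighted monomials as in Evertse--Ferretti \cite{EF}. The ramified primes divide the determinant to a high power, which nearly cancels the covolume of the ring of integers.

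Part (a) uses class field theory. In the one tight case we use an idea of Kl\"uners \cite{kluners}: a single class number can pay for several steps of the induction at once.

\subsection{Consequences}

The uniform exponent conjecture of \cite{LO} asks for a bound $N(K,G;X)\ll X^{O(1)}$ with an absolute exponent. Theorem \ref{thm:intro}(b) proves it for groups of order at most exponential in the degree. In particular, no condition on the classical composition factors is needed.

\begin{corollary}\label{cor:uniform}
There is an absolute constant $C$ such that, if $m_0\ge4$ and $G$ has no composition factor $A_m$ with $m>m_0$, then $N(K,G;X)\ll X^{C\log m_0}$.
\end{corollary}

Our bounds are also strong enough to serve as input to \cite{ALOWW}, where they produce Malle's exponent exactly.

\begin{corollary}\label{cor:wreath}
There is an absolute constant $c_0>0$ with the following property. Let $m\ge2$ have least prime factor $\ell$, and let $B$ be a nontrivial transitive group. Suppose that either
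\begin{enumerate}
\item[(a)] $B$ is solvable and $a(B)\ge\ell$, or
\item[(b)] $\beta(B)\le c_0$ and $K$ has a $B$-extension.
\end{enumerate}
Then $G=C_m\wr B$ satisfies $N(K,G;X)\sim cX^{1/a(G)}(\log X)^{b-1}$ for some $b,c>0$.
\end{corollary}

Since we count one discriminant at a time, the results also apply to other orderings and to arbitrary local conditions; see Corollary \ref{cor:orderings}.

\subsection{Layout of the Paper}

Section \ref{sec:statements} states the bounds for a fixed discriminant, and Section \ref{sec:lemmas} collects four lemmas. The determinant argument is in Section \ref{sec:fiber}, and the two inductions are in Section \ref{sec:inductions}. Section \ref{sec:cor} deduces the results stated above. Section \ref{sec:remarks} describes what remains open, and the appendix lists some exponents in degree $9$.

\section{Definitions and Statements of the Main Results}\label{sec:statements}

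All homomorphisms from Galois groups are continuous. If $\pi:G_K\to S_n$ has transitive image, then
\[
F_\pi=\{x\in\overline K^{\,n}:\sigma(x_i)=x_{\pi(\sigma)i}\text{ for all }\sigma\in G_K\text{ and all }i\}
\]
is a field of degree $n$ over $K$, and the coordinates of $x\in F_\pi$ are its conjugates. Let $\OO_\pi$ be its ring of integers and $D(\pi)$ the norm of its relative discriminant. Each isomorphism class of extensions arises from at most $n!$ homomorphisms, so up to bounded factors we may count either $G$-extensions or surjections $G_K\to G$. We write $D_L$ for the absolute value of the discriminant of a number field $L$, and $h(L)$ for its class number.

We use the following standard facts throughout. A tame prime with inertia generator $g$ has discriminant exponent $\ind(g)$, and
\[
\tfrac12|\supp(g)|\le\ind(g)\le|\supp(g)|\,,
\]
where $\supp(g)$ is the set of points moved by $g$. In fields of bounded degree all discriminant exponents are bounded. Hence wild primes contribute a bounded factor, and fields of bounded degree unramified outside the prime factors of $D$ have only $O(D^\epsilon)$ different discriminants.

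\begin{definition}
Let $\delta(K,G)$ be the infimum of the $\delta\ge0$ for which the number of surjections $\pi:G_K\to G$ with $D(\pi)=D$ is $O(D^\delta)$ as $D\to\infty$.
\end{definition}

\begin{theorem}\label{thm:fiber}
Let $G\subset S_n$ be transitive and $N\normal G$, and let $\gamma_0,\gamma$ be as in \eqref{eq:gamma}. For every $\overline\pi:G_K\to G/N$ and every $D\ge1$, the number of surjections $\pi:G_K\to G$ which lift $\overline\pi$ and have $D(\pi)=D$ is
\[
\ll_{K,n}\min\left\{D^{1+900\gamma_0},\ D^{14\sqrt\gamma+420\gamma}\right\}.
\]
\end{theorem}

\begin{theorem}\label{thm:all}
There is an absolute constant $C$ such that $\delta(K,G)\le C(\beta(G)+\sqrt{\beta(G)})$ for all $K$ and all transitive $G$.
\end{theorem}

\begin{theorem}\label{thm:solvable}
Let $k$ be a number field. The number of degree $n$ extensions $F/k$ with solvable Galois closure and $D_F=D$ is
\[
\ll_{n,[k:\Q],\epsilon}(D/D_k)^{1/2}D^\epsilon\,.
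\]
In particular, $\delta(K,G)\le1/2$ for every solvable transitive $G$.
\end{theorem}

\section{Technical Lemmas}\label{sec:lemmas}

Fix embeddings of $\overline\Q$ into $\C$ and into each $\overline\Q_p$. Let $\|\cdot\|$ be the supremum norm on complex vectors. Given a prime $q$, a vector of algebraic integers has a \emph{reduction} with entries in $\overline\F_q$. The first lemma says that small integers from different fields rarely have the same reduction.

\begin{lemma}\label{lem:overlap}
Let $\pi,\pi':G_\Q\to S_n$ have transitive images, with $F_\pi\not\cong F_{\pi'}$. Let $H\ge1$ and let $q>2nH^5$ be prime. Then at most $(2H+1)^{n/2}$ elements $x\in\OO_\pi$ with $\|x\|\le H$ have the same reduction as some $y\in\OO_{\pi'}$ with $\|y\|\le H$.
\end{lemma}

\begin{proof}
Let $U\subset F_\pi\times F_{\pi'}$ be the $\Q$-span of all such pairs $(x,y)$, and let $U^j$ be the span of the $j$-fold products of elements of $U$. Since $(1,1)\in U$, we have $U^j\subset U^{j+1}$. Put $T(x,y)=\Tr(x)-\Tr(y)$. On a product of five of our pairs, $T$ is an integer divisible by $q$ and of absolute value at most $2nH^5$. Hence $T(U^5)=0$.

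Suppose that the projection $U_1\subset F_\pi$ of $U$ has dimension greater than $n/2$. For nonzero $z\in F_\pi$ the form $\Tr(zxx')$ is nondegenerate, so it does not vanish on $U_1\times U_1$. Thus $U^2$ projects onto $F_\pi$, and $\dim U^2\ge n$. On the other hand, $U^3$ is orthogonal to $U^2$ under the nondegenerate form $T(uu')$ on a space of dimension $2n$, so $\dim U^3\le n$. Therefore $U^2=U^3$ is a subalgebra which projects isomorphically onto $F_\pi$. The second projection then embeds $F_\pi$ in $F_{\pi'}$, a contradiction.

So the elements $x$ lie in a real subspace of dimension at most $n/2$. Distinct elements of $\OO_\pi$ are at distance at least $1$, and the bound follows by packing balls of radius $1/2$.
\end{proof}

For the next lemma, let $N\subset S_d$ permute the variables $X_1,\dots,X_d$. Let $f_1,\dots,f_J$ be the sums over the $N$-orbits of monomials of degree at most $t$. There are $\binom{t+d}{d}$ such monomials, so $J\ge t^d/(d!\,|N|)$.

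\begin{lemma}\label{lem:det}
Suppose that $t$ is sufficiently large in terms of $d$. Let $R$ be the ring of integers of a finite extension of $\Q_p$, with valuation $v$ normalized by $v(p)=1$. Let $Y_1,\dots,Y_d$ be obtained from $X_1,\dots,X_d$ by an affine change of variables invertible over $R$. Give $Y_i$ a weight $w_i\in[0,1]\cap\frac1{d!}\Z$. Let $Z\subset N$ be a subgroup which preserves the $R$-span of the $Y_i$ of each given weight.

If $x_1,\dots,x_J\in R^d$ satisfy $v(Y_i(x_j))\ge w_i$ for all $i,j$, then
\[
\frac{d+1}{tJ}\,v\big(\det(f_i(x_j))\big)\ \ge\ \sum_iw_i-\Big(2\log\big(2[N:Z]\big)\sum_iw_i^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume $w\ne0$. Give the monomial $Y^\alpha$ the weight $w\cdot\alpha$. The group $Z$ preserves weights, so the $R$-module of $Z$-invariant polynomials of degree at most $t$ has a basis $\mathcal B$ whose elements $b$ are homogeneous for the weight. They satisfy $v(b(x_j))\ge w(b)$. Each $f_i$ is an $R$-linear combination of $\mathcal B$. By the Cauchy--Binet formula, the left side of the claimed inequality is therefore at least
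\[
\overline w=\frac1J\sum_{b\in\mathcal B'}\frac{(d+1)w(b)}t
\]
for some subset $\mathcal B'\subset\mathcal B$ of size $J$. For $\lambda>0$, convexity gives
\begin{equation}\label{eq:jensen}
Je^{-\lambda\overline w}\le\sum_{b\in\mathcal B}e^{-\lambda(d+1)w(b)/t}.
\end{equation}

We evaluate the right side by averaging traces over $Z$. Diagonalize $z\in Z$ on the span of the $Y_i$ of each weight, and let $\zeta_1,\dots,\zeta_d$ be its eigenvalues, viewed as complex roots of unity. Then $z$ contributes
\[
\frac1{|Z|}\sum_{|\alpha|\le t}\zeta^\alpha e^{-\lambda(d+1)w\cdot\alpha/t}.
\]
If $z\ne1$ then some $\zeta_i\ne1$. The sum over $\alpha_i$ is then a bounded geometric sum, and the contribution is $O(t^{d-1})$. For $z=1$ we have a Riemann sum. So as $t\to\infty$ the right side of \eqref{eq:jensen} is
\[
\frac{t^d}{d!\,|Z|}\left(\mathbb E\,e^{-\lambda(d+1)w\cdot u}+o(1)\right),
\]
where $u$ is uniform on the simplex $\{u_i\ge0,\ \sum u_i\le1\}$.

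Let $e_0,\dots,e_d$ be independent exponential random variables of mean $1$, with sum $s$. We can realize $u$ as $(e_1/s,\dots,e_d/s)$, and this vector is independent of $s$. Since $\mathbb Es=d+1$, Jensen's inequality gives
\[
\mathbb E\,e^{-\lambda(d+1)w\cdot u}\le\mathbb E\,e^{-\lambda s\,w\cdot u}=\prod_i\frac1{1+\lambda w_i}\le\exp\Big(-\lambda\sum_iw_i+\frac{\lambda^2}2\sum_iw_i^2\Big).
\]
Using the lower bound for $J$, we find for large $t$ that
\[
\overline w\ge\sum_iw_i-\frac\lambda2\sum_iw_i^2-\frac{\log(2[N:Z])}\lambda\,.
\]
Take $\lambda^2=2\log(2[N:Z])/\sum w_i^2$. For given $d$ there are finitely many choices of $N$, $Z$, $w$ and the eigenvalues, so the required size of $t$ depends only on $d$.
\end{proof}

\begin{lemma}\label{lem:support}
Let $G\subset S_n$ be transitive, $N\normal G$, and $Y\subset\{1,\dots,n\}$. The subgroup $N_Y$ of elements of $N$ with support in $Y$ has order at most $|N|^{|Y|/n}$. In particular,
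\begin{equation}\label{eq:abeta}
\frac{\log2}{a(G)}\le2\beta(G)\,.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\nu\in N$ uniformly, so that the tuple $(\nu(1),\dots,\nu(n))$ has entropy $\log|N|$. For each $g\in G$, its restriction to the complement of $gY$ has entropy $\log[N:N_Y]$. Every point lies in a proportion $1-|Y|/n$ of these complements. Shearer's inequality \cite{CGFS} says that the average entropy of the restrictions is at least this proportion of the total entropy. Thus $\log[N:N_Y]\ge(1-|Y|/n)\log|N|$, as required. For \eqref{eq:abeta}, take $N=G$ and let $Y$ be the support of an element of index $a(G)$.
\end{proof}

Let $S$ be a finite set of rational primes. For a number field $k$, let $G_k^S$ be the Galois group of its maximal extension unramified outside $S$ and infinity.

\begin{lemma}\label{lem:subquotient}
Let $B$ be a finite $G_k^S$-module whose order has all its prime factors in $S$, and let $A$ be a subquotient of $B$. Then
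\[
|H^1(G_k^S,A)|\ll_{|B|,[k:\Q]}|H^1(G_k^S,B)|\,.
\]
\end{lemma}

\begin{proof}
If $A\subset B$, the kernel of $H^1(A)\to H^1(B)$ has order at most $|B/A|$. It remains to treat $A=B/B'$. The cokernel of $H^2(B)\to H^2(A)$ embeds in $H^3(B')$. This group is isomorphic to $\prod_{v\text{ real}}H^3(k_v,B')$ by \cite[Theorem I.4.10]{milne}, so it has bounded order. Tate's Euler characteristic formula \cite[Theorem I.5.1]{milne},
\[
\frac{|H^0(M)|\,|H^2(M)|}{|H^1(M)|}=|M|^{-[k:\Q]}\prod_{v\mid\infty}|H^0(k_v,M)|\,,
\]
shows that $|H^1(M)|\asymp|H^2(M)|$ for $M=A$ and $M=B$. The lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:fiber}}\label{sec:fiber}

The idea is as follows. If there were many lifts, we could find many small integers from the corresponding fields which are in general position over $\C$, but whose reductions modulo an auxiliary prime $q$ lie in an affine subspace of large codimension. Their determinant would be nonzero and more divisible than its size allows.

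\medskip\noindent\textbf{Step 1: reduction to $\Q$.}
Let $k=[K:\Q]$, and fix coset representatives for $G_K$ in $G_\Q$, one of which is $1$. Inducing permutation representations sends the lifts $\pi$ injectively to homomorphisms $G_\Q\to G\wr S_k\subset S_{nk}$. These have transitive images, and they all agree modulo $N^k$. The field attached to the induced homomorphism is $F_\pi$, which has absolute discriminant $D_K^nD(\pi)$.

Call a rational prime $p$ \emph{good} if $p>nk$ and $p\nmid D_K$. At a good prime, inertia is tame and is generated by some $g=(g_1,\dots,g_k)\in G^k$. We have $|g^{N^k}|=\prod|g_i^N|$ and $\ind(g)=\sum\ind(g_i)$.

Now rename $nk$, $N^k$ and $D_K^nD$ as $n$, $N$ and $D$, keeping the values of $\gamma_0$ and $\gamma$. We must bound a set $\mathcal P$ of homomorphisms $G_\Q\to S_n$. They have transitive images normalizing $N$, they agree modulo $N$, and they have discriminant $D$. Moreover
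\begin{equation}\label{eq:hyp}
\log(2|N|)\le\gamma_0n\le\gamma n,\qquad \log(2|g^N|)\le\gamma\ind(g)
\end{equation}
for every inertia generator $g\ne1$ at a good prime.

We prove the two bounds together. Let $\eta=\gamma_0$ for the first and $\eta=\gamma$ for the second, and put
\[
r=\lceil900\eta\rceil,\qquad d=rn,\qquad
\kappa=\begin{cases}0&\text{for the first bound,}\\ r/2-\sqrt{r\eta}&\text{for the second.}\end{cases}
\]
Note that $30\eta\le\sqrt{r\eta}\le r/30$. It suffices to show that
\begin{equation}\label{eq:goal}
|\mathcal P|\ll D^{r/2-\kappa+13\sqrt{r\eta}}.
\end{equation}
Indeed, in the first case this exponent is less than $r\le1+900\gamma_0$. In the second it equals $14\sqrt{r\gamma}\le14\sqrt\gamma+420\gamma$.

\medskip\noindent\textbf{Step 2: fixing local data.}
We may assume that $D$ is large in terms of $K$ and $n$. Put $H=D^{3/n}$, and choose a prime $q\nmid D$ with $D^{16/n}\le q\le2D^{16/n}$. This is possible because $D$ has at most $n$ prime factors in that range. We have $q>2nH^5$.

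For each good $p\mid D$, fix an element $\tau_p$ of the inertia group which generates its tame quotient. Partition $\mathcal P$ according to the images of all the $\tau_p$, of a Frobenius element at $q$, and of complex conjugation. There are $O(D^\epsilon)$ parts. Put
\[
\theta=r/2-\kappa+12.5\sqrt{r\eta}<r,\qquad M=\lceil D^\theta\rceil.
\]
To prove \eqref{eq:goal}, it is enough to show that no part contains $M$ homomorphisms with pairwise nonisomorphic fields. Suppose that $\mathcal Q$ is such a set of $M$ homomorphisms. Let $g_p$, $\phi$ and $c$ be the common images of $\tau_p$, of Frobenius at $q$, and of complex conjugation.

For $\pi\in\mathcal Q$, the ring $\OO_\pi$ is a lattice of covolume $\asymp D^{1/2}$ in
\[
E=\{x\in\C^n:\overline{x_i}=x_{ci}\}\,,
\]
which is a real form of $\C^n$. Its reduction lies in
\[
A=\{x\in\overline\F_q^{\,n}:x_i^q=x_{\phi i}\}\,,
\]
which is an $\F_q$-form of $\overline\F_q^{\,n}$. Neither $E$ nor $A$ depends on $\pi$.

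\medskip\noindent\textbf{Step 3: choosing the points.}
Let $N$ act diagonally on $(\C^n)^r=\C^d$. Fix $t$ and $f_1,\dots,f_J$ as in Lemma \ref{lem:det}; these do not depend on $D$. The $f_i$ are linearly independent as functions on $E^r$. So there are open balls $U_1,\dots,U_J$ inside the unit ball of $E^r$ such that $\det(f_i(x_j))\ne0$ whenever $x_j\in U_j$ for all $j$. They depend only on $N$, $r$, $t$ and $c$. Each $f_i$ is homogeneous, so the same holds when $x_j\in HU_j$.

By \cite[Theorem 3.1]{BSTTTZ}, the ring $\OO_\pi$ has a basis of vectors of norm $O_n(D^{1/n})=o(H)$. Hence
\[
|\OO_\pi^r\cap HU_j|\gg H^dD^{-r/2}=D^{5r/2}.
\]
These points have distinct reductions, because the kernel of reduction on $\OO_\pi$ is $q\OO_\pi$ and $q>2H$. By Lemma \ref{lem:overlap}, two different members of $\mathcal Q$ have $O(H^{rn/2})=O(D^{3r/2})$ of these reductions in common. Let $\mathcal R_j\subset A^r$ be the set of reductions of all points of $\bigcup_{\pi\in\mathcal Q}(\OO_\pi^r\cap HU_j)$. Since $M=o(D^r)$, inclusion--exclusion gives
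\[
|\mathcal R_j|\ge c_1MD^{5r/2}
\]
for a constant $0<c_1\le1$.

Let $m\ge0$ be the largest integer with $4Jq^m\le c_1MD^{5r/2}$. Then $q^m\le D^{7r/2}$, so
\begin{equation}\label{eq:m}
m\le d/4,\qquad(m+1)\log q\ge(\theta+5r/2)\log D-O(1).
\end{equation}
Choose an affine map $h:A^r\to\F_q^m$ uniformly at random. Its values at distinct points are uniform and pairwise independent, as in universal hashing \cite{CW}. By Chebyshev's inequality, $h$ has no zero on $\mathcal R_j$ with probability at most $q^m/|\mathcal R_j|\le1/(4J)$. It fails to be surjective with probability at most $q^{m-d}\le1/2$.

We can therefore fix a surjective $h$, members $\pi_j\in\mathcal Q$, and points $x_j\in\OO_{\pi_j}^r\cap HU_j$ whose reductions are zeros of $h$. Put
\[
\Theta=\det(f_i(x_j))\ne0\,.
\]

\medskip\noindent\textbf{Step 4: the size of $\Theta$.}
An element $\sigma\in G_\Q$ permutes the coordinates of $x_j$ by $\pi_j(\sigma)$. Since $\pi_j(\sigma)$ normalizes $N$, this substitution permutes the orbit sums $f_i$. The permutation of the $f_i$ depends only on $\pi_j(\sigma)N$, so it is the same for every $j$. Thus $\sigma\Theta=\pm\Theta$, and $\Theta^2$ is a nonzero rational integer.

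Also $|\Theta|\ll H^{tJ}$. Writing $\nu_p=\frac{d+1}{tJ}v_p(\Theta)\ge0$, we obtain
\begin{equation}\label{eq:product}
\sum_p\nu_p\log p\le(d+1)\log H+O(1)=\left(3r+\frac3n\right)\log D+O(1).
\end{equation}

\medskip\noindent\textbf{Step 5: divisibility at $q$.}
The components of $h$ extend to $m$ affine functions on $\overline\F_q^{\,d}$ with independent linear parts. Complete them to a coordinate system, and lift it to coordinates $Y_1,\dots,Y_d$ over the integers of an unramified extension of $\Q_q$. The coordinates of the $x_j$ are also unramified at $q$, so $v_q(Y_i(x_j))\ge1$ for $i\le m$. Apply Lemma \ref{lem:det} with $Z=1$, with $m$ weights equal to $1$ and the rest $0$. By \eqref{eq:hyp} and \eqref{eq:m},
\begin{equation}\label{eq:q}
\nu_q\ge m-\sqrt{2m\log(2|N|)}\ge m-n\sqrt{r\eta/2}\,.
\end{equation}

\medskip\noindent\textbf{Step 6: divisibility at the ramified primes.}
We claim that
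\begin{equation}\label{eq:p}
\sum_{p\mid D}\nu_p\log p\ge\kappa\log D-O(1).
\end{equation}
For the first bound $\kappa=0$ and there is nothing to prove, so consider the second. Let $p\mid D$ be good, and write $g=g_p$ and $\tau=\tau_p$. For $l\le n$, the number $\zeta_l=\tau(p^{1/l})/p^{1/l}$ is a primitive $l$th root of unity. For each cycle $(i,gi,\dots,g^{l-1}i)$ of $g$ on the $d$ variables and each $0\le u<l$, define
\[
Y=\sum_{s=0}^{l-1}\zeta_l^{-us}X_{g^si}\,,\qquad\text{with weight }u/l\,.
\]
Since $p\nmid l$, this change of variables is invertible over the $p$-adic integers of a suitable extension.

We have $\tau(Y(x_j))=\zeta_l^uY(x_j)$. So $Y(x_j)p^{-u/l}$ is fixed by inertia, and is either zero or of integer valuation. As $Y(x_j)$ is integral, it follows that $v_p(Y(x_j))\ge u/l$.

The forms $Y$ of a given weight span an eigenspace of $g$, which is preserved by $Z=C_N(g)$. Here $[N:Z]=|g^N|$. A cycle of length $l$ contributes $(l-1)/2$ to $\sum w_i$ and at most $(l-1)/2$ to $\sum w_i^2$. Lemma \ref{lem:det} and \eqref{eq:hyp} now give
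\[
\nu_p\ge\frac r2\ind(g)-\sqrt{r\ind(g)\log(2|g^N|)}\ge\kappa\ind(g)\,.
\]
The sum of $\ind(g_p)\log p$ over good $p\mid D$ is $\log D-O(1)$, which proves \eqref{eq:p}.

\medskip\noindent\textbf{Step 7: conclusion.}
Insert \eqref{eq:m}, \eqref{eq:q} and \eqref{eq:p} into \eqref{eq:product}, and use $\log q=\frac{16}n\log D+O(1)$. This yields
\[
\theta\le\frac r2-\kappa+\frac{19}n+8\sqrt2\,\sqrt{r\eta}+O\left(\frac1{\log D}\right).
\]
By \eqref{eq:hyp} we have $\eta\ge(\log2)/n$, so $19/n\le28\eta\le\sqrt{r\eta}$. Since $1+8\sqrt2<12.5$, this contradicts the definition of $\theta$ when $D$ is large. No constant in the argument depends on $\overline\pi$, so Theorem \ref{thm:fiber} follows. \qed

\section{Proofs of Theorems \ref{thm:all} and \ref{thm:solvable}}\label{sec:inductions}

\subsection{Arbitrary Groups}

We use a theorem of Liebeck--Saxl \cite[Theorem 2]{LS}, which depends on the classification of finite simple groups. If $P$ is a primitive group, then either every nonidentity element moves at least a third of the points, or
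\begin{equation}\label{eq:cameron}
A_m^j\subset P\subset S_m\wr S_j\qquad(m\ge5)\,,
\end{equation}
acting on the $j$-tuples of $s$-element subsets of $\{1,\dots,m\}$, with $1\le s\le m/2$.

In the case \eqref{eq:cameron}, let $y\in P$ move a proportion $\varphi$ of the tuples. If $y$ permutes the $j$ coordinates nontrivially, then one coordinate of a fixed tuple is determined by another, so $\varphi\ge1/2$. Otherwise $y=(y_1,\dots,y_j)$. Choose a random $s$-subset $I$ and a random $x\in I$. Given that $y_ix\ne x$, the probability that $y_ix\notin I$ is $(m-s)/(m-1)\ge1/2$. Hence $\varphi\ge|\supp(y_i)|/(2m)$ for every $i$. We draw two conclusions.
\begin{enumerate}
\item[(i)] If $m\le6$ and $y\ne1$, then $\varphi\ge1/6$.
\item[(ii)] In the natural action of $S_m\wr S_j$ on $mj$ points, $y$ moves a proportion at most $2\varphi$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:all}]
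Write $\beta=\beta(G)$. Choose a minimal block $B$ of size $b\ge2$, allowing $b=n$. Its stabilizer induces a primitive group $P$ on $B$. Let $N$ be the kernel of the action of $G$ on the translates of $B$, so that $\overline G=G/N$ is transitive of degree $n/b$.

We claim that, for an absolute constant $C_1$, each $\overline\pi:G_K\to\overline G$ has
\begin{equation}\label{eq:claim}
\ll D^{C_1\left(\frac{\log|N|}n+\sqrt\beta\right)}
\end{equation}
surjective lifts with $D(\pi)=D$, uniformly in $\overline\pi$. We may assume $N\ne1$. By (i), one of the following cases holds.

\medskip\noindent\emph{Case 1: every nonidentity element of $P$ moves at least $b/6$ points.}
Given $g\ne1$, let $Y$ be the union of the blocks which meet $\supp(g)$. Then $|Y|\le6|\supp(g)|\le12\ind(g)$. For $\nu\in N$, the commutator $g^{-1}\nu g\nu^{-1}$ lies in $N_Y$. So Lemma \ref{lem:support} gives $|g^N|\le|N|^{12\ind(g)/n}$. Together with \eqref{eq:abeta}, this shows that
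\[
\gamma(N)\le\frac{12\log|N|}n+\frac{\log2}{a(G)}\le\frac{12\log|N|}n+\min\{1,2\beta\}\,.
\]
Thus $\gamma(N)\le14\beta$ and $\gamma(N)\le12(\log|N|)/n+\sqrt{2\beta}$. The second bound of Theorem \ref{thm:fiber} gives \eqref{eq:claim}.

\medskip\noindent\emph{Case 2: $P$ is as in \eqref{eq:cameron} with $m\ge7$.}
We pass to another action of $G$. The group $A_m^j$ is the unique minimal normal subgroup of $P$, and its centralizer in $P$ is trivial. Let $T\subset N$ be a minimal normal subgroup of $G$; it is a product of isomorphic simple groups. Its image in $P$ is nontrivial and normal, so it contains $A_m^j$. Being a product of simple groups, the image must equal $A_m^j$.

Therefore $T\cong A_m^u$ for some $u$, and $G$ permutes the simple factors transitively. An element of $N$ which centralizes $T$ is trivial on every block, so $C_N(T)=1$. The conjugation map $G\to\Aut(T)=S_m\wr S_u$ thus gives a transitive action on a set $\Omega'$ of size $n'=mu$, in which $N$ acts faithfully. Moreover
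\[
\log|N|\ge u\log(m!/2)\ge n'.
\]

For each block $B'$, let $\Omega'(B')\subset\Omega'$ consist of the $mj$ points belonging to the factors of $T$ which act nontrivially on $B'$. By transitivity, these sets cover every point of $\Omega'$ equally often. The proportion of $\Omega'(B')$ moved by $g\in G$ is at most twice the proportion of $B'$ moved by $g$. This is trivial if $gB'\ne B'$, and it is (ii) otherwise. Averaging over the blocks shows that the index of $g$ on $\Omega'$ is at most $4(n'/n)\ind(g)$.

A lift $\pi$ of $\overline\pi$ is determined by the resulting action $\pi'$ on $\Omega'$, and these actions agree modulo $N$. We have $D(\pi')\ll D^{4n'/n}$, and $D(\pi')$ takes $O(D^\epsilon)$ values. By the first bound of Theorem \ref{thm:fiber}, the number of lifts is
\[
\ll D^{\frac4n\left(n'+900\log(2|N|)\right)+\epsilon}.
\]
Since $n'\le\log|N|$, this proves \eqref{eq:claim}.

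\medskip
We now show by induction on $n$ that $\delta(K,G)\le C_1(\beta+4\sqrt\beta)$, the case $n=1$ being trivial. The discriminant $D(\overline\pi)$ of the degree $n/b$ subfield satisfies $D(\overline\pi)^b\mid D(\pi)$. Hence
\[
\delta(K,G)\le C_1\left(\frac{\log|N|}n+\sqrt\beta\right)+\frac{\delta(K,\overline G)}b\,.
\]
We have $\beta(\overline G)/b=\beta-(\log|N|)/n$ and $\sqrt{\beta(\overline G)}/b\le\sqrt{\beta/2}$. Since $1+4/\sqrt2<4$, the induction closes.
\end{proof}

\subsection{Solvable Groups}

\begin{proof}[Proof of Theorem \ref{thm:solvable}]
We induct on $n$, for all base fields at once. The case $n=1$ is trivial. Implied constants depend only on $n$, $[k:\Q]$ and $\epsilon$, and $\epsilon$ may change from line to line.

Let $S$ be the set of primes dividing $n!\,D$, and put $\Gamma=G_k^S$. Every field below has bounded degree and is unramified outside $S$. At the cost of a factor $D^\epsilon$, we may therefore fix the discriminants of all these fields.

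If $F/k$ has a proper intermediate field $F_1$, the inductive hypothesis bounds the number of towers by $O((D_{F_1}/D_k)^{1/2}(D/D_{F_1})^{1/2}D^\epsilon)$, as required.

So suppose that $F/k$ is primitive. Then $n=\ell^j$ is a prime power, and the Galois group is $V\rtimes P$ acting affinely on $V=\F_\ell^j$, with $P\subset\mathrm{GL}(V)$ solvable and irreducible. Fix this group. We count surjections $\pi:\Gamma\to V\rtimes P$. If the linear part $\rho:\Gamma\to P$ is given, then $\pi$ is determined by a cocycle, so there are $O(|H^1(\Gamma,V)|)$ choices for it.

Through $\rho$, each orbit $O$ of $P$ on $V-\{0\}$ defines an extension $L_O/k$ of degree $|O|<n$. An affine map has either no fixed points or as many as its linear part. Applying this to all its powers and using Burnside's lemma, we see that its index is at least that of its linear part. The linear action on $V$ corresponds to the algebra $k\times\prod_OL_O$, so
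\begin{equation}\label{eq:resolvent}
\prod_OD_{L_O}\ll D/D_k\,.
\end{equation}

Let $e$ be a bounded integer with all its prime factors in $S$. By Shapiro's lemma,
\[
H^1(\Gamma,(\Z/e\Z)[O])=\Hom(G_{L_O}^S,\Z/e\Z)\,.
\]
By class field theory, this group contains $\Hom(\Cl(L_O),\Z/e\Z)$ with index $O(1)^{|S|}\ll D^\epsilon$. So Lemma \ref{lem:subquotient} and the standard bound $h(L)\ll D_L^{1/2+\epsilon}$ give
\begin{equation}\label{eq:H1}
|H^1(\Gamma,A)|\ll D_{L_O}^{1/2}D^\epsilon\qquad\text{for every subquotient $A$ of }(\Z/e\Z)[O]\,.
\end{equation}
In the same way $|\Hom(\Gamma,\{\pm1\})|\ll D_k^{1/2}D^\epsilon$. This settles $n=2$, where $D_k\le D/D_k$. For $n\ge3$ there are three cases.

\medskip\noindent\emph{Case 1: $P$ has two different orbits $O,O'$ on $V-\{0\}$.}
Both orbits span $V$. So $L_{O'}$ determines $\rho$ up to $O(1)$ choices, and by induction there are $O(D_{L_{O'}}^{1/2}D^\epsilon)$ possibilities for $\rho$. Also $V$ is a quotient of $\F_\ell[O]$, so \eqref{eq:H1} gives $|H^1(\Gamma,V)|\ll D_{L_O}^{1/2}D^\epsilon$. Now apply \eqref{eq:resolvent}.

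\medskip
In the remaining cases $O=V-\{0\}$ is a single orbit. Write $L=L_O$. By \eqref{eq:resolvent}, it suffices to bound the number of $\pi$ by $O(D_L^{1/2}D^\epsilon)$.

\medskip\noindent\emph{Case 2: $P$ is transitive on $V-\{0\}$ and $\ell$ is odd.}
The map $x\mapsto-x$ defines an involution of $L/k$. Its fixed field $L^+$ corresponds to $O/\{\pm1\}$. By induction there are $O((D_{L^+}/D_k)^{1/2}D^\epsilon)$ choices for the action of $\Gamma$ on $O/\{\pm1\}$. Only the scalars $\pm1$ act trivially on this set, so the action determines $\rho$ up to an element of $\Hom(\Gamma,\{\pm1\})$. Thus there are $O(D_{L^+}^{1/2}D^\epsilon)$ choices for $\rho$.

The module $V$ is a quotient of the $(-1)$-eigenspace of the involution on $\F_\ell[O]$. Taking $(-1)$-eigenspaces in the proof of \eqref{eq:H1} gives
\[
|H^1(\Gamma,V)|\ll D^\epsilon\,|\Cl(L)[\ell^\infty]^-|\ll D^\epsilon\,h(L)/h(L^+)\,.
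\]
The last step holds because $\Cl(L)[\ell^\infty]^+\cong\Cl(L^+)[\ell^\infty]$ and $h(L^+)\mid2h(L)$.

Let $\chi$ be the quadratic character of $L/L^+$. The convexity bound gives $L(1,\chi)\ll D^\epsilon$. By Friedman--Skoruppa \cite{FS}, the ratio of the regulator of $L$ to that of $L^+$ is bounded below in terms of the degree. The class number formula therefore yields the known bound $h(L)/h(L^+)\ll(D_L/D_{L^+})^{1/2}D^\epsilon$ (compare \cite{LOWW}). Multiplying by the number of $\rho$ finishes this case.

\medskip\noindent\emph{Case 3: $P$ is transitive on $V-\{0\}$ and $n=2^j\ge4$.}
Huppert \cite{huppert} showed that a solvable doubly transitive group consists of semilinear affine maps of a finite field, unless its degree is $3^2$, $5^2$, $7^2$, $11^2$, $23^2$ or $3^4$. So we may take $V=\F_n$ and $P\subset\F_n^\times\rtimes\Z/j\Z$, where $\Z/j\Z$ acts by field automorphisms.

Build $\pi$ in three stages: choose a homomorphism to $\Z/j\Z$, lift it to $\F_n^\times\rtimes\Z/j\Z$, and lift again to $V\rtimes(\F_n^\times\rtimes\Z/j\Z)$. If each choice is made uniformly at random, a given $\pi$ is reached with probability $|Z^1(\Gamma,A_\pi)|^{-1}$. Here
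\[
A_\pi=\Z/j\Z\oplus\F_n^\times\oplus V\,,
\]
where $\Gamma$ acts trivially on the first summand, by field automorphisms on the second, and by $\rho$ on the third. These probabilities sum to at most $1$. So the number of $\pi$ under consideration is $O(\max_\pi|H^1(\Gamma,A_\pi)|)$, with the maximum taken over those same $\pi$.

Let $\Z[O]^0\subset\Z[O]$ be the submodule of elements with coefficient sum zero, and let $\xi=\sum_{x\in O}[x]$. The map
\[
\Z\xi\oplus\Z[O]^0\longrightarrow A_\pi\,,\qquad a\xi+\sum_xc_x[x]\longmapsto\Big(a,\ \prod_xx^{c_x},\ \sum_xc_xx\Big)
\]
is $\Gamma$-equivariant, since $\sum c_x=0$. It is surjective, because $\Z[O]^0$ maps onto each of $\F_n^\times$ and $V$, and these have coprime orders. Its domain has index $n-1$ in $\Z[O]$. Hence $A_\pi$ is a subquotient of $(\Z/e\Z)[O]$ for $e=2j(n-1)^2$. Now \eqref{eq:H1} gives $|H^1(\Gamma,A_\pi)|\ll D_L^{1/2}D^\epsilon$, which completes the proof.
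\end{proof}

\section{Proofs of the Corollaries}\label{sec:cor}

We first pass from one discriminant to a counting function, in the generality of \cite[Section 2]{alberts}. Let $\inv$ be an admissible ordering and $\Sigma$ a family of local conditions. The function $N_{\inv}(K,\Sigma;X)$ counts the surjections $\pi:G_K\to G$ which satisfy $\Sigma$ and have $\Nm\inv(\pi)<X$. The invariant $a_{\inv}(\Sigma)$ is the limit inferior, over primes $\mathfrak p$, of the least exponent of $\mathfrak p$ in $\inv$ among the ramified local homomorphisms allowed by $\Sigma$.

\begin{corollary}\label{cor:orderings}
Let $G\subset S_n$ be transitive. Suppose that $D(\pi)\ll(\Nm\inv(\pi))^\mu$ for all surjections $\pi$ satisfying $\Sigma$. Then
\[
N_{\inv}(K,\Sigma;X)\ll X^{1/a_{\inv}(\Sigma)+\mu\,\delta(K,G)+\epsilon}\,.
\]
\end{corollary}

\begin{proof}
Let $a\le a_{\inv}(\Sigma)$ be positive and finite. For each $\pi$ being counted, the product of the ramified primes has norm $O(X^{1/a})$. There are $O(X^{1/a})$ such ideals, and each allows $O(X^\epsilon)$ values of $D(\pi)$. Each value is $O(X^\mu)$, and so is taken by $O(X^{\mu\delta(K,G)+\epsilon})$ surjections.
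\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Taking $\inv=\disc$ and no local conditions gives $N(K,G;X)\ll X^{1/a(G)+\delta(K,G)+\epsilon}$. Part (a) follows from Theorem \ref{thm:solvable}. Part (b) follows from Theorem \ref{thm:all} and \eqref{eq:abeta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inductive}]
Fix $\overline\pi$, and let $\pi$ be a lift with $D(\pi)\le X$. A prime which ramifies in $\pi$ but not in $\overline\pi$ has inertia group inside $N$, so its discriminant exponent is at least $a(N)$. The product of these primes therefore has norm at most $Y=(X/\Nm\overline{\disc}(\overline\pi))^{1/a(N)}$. So $D(\pi)$ takes $O(YX^\epsilon)$ values. Apply Theorem \ref{thm:fiber} to each value and sum over $\overline\pi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uniform}]
Under this hypothesis, Mar\'oti \cite[Corollary 1.5]{maroti} proves that $|G|\le(m_0!)^{(n-1)/(m_0-1)}\le m_0^n$. Thus $\beta(G)\le\log m_0$, and Theorem \ref{thm:intro}(b) applies.
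\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wreath}]
By \cite[Corollary 1.3]{ALOWW}, the asymptotic formula holds if $K$ has a $B$-extension and $N(K,B;X)\ll X^\theta$ for some $\theta<\frac12+\frac1{\ell-1}$. In case (a), a $B$-extension exists by Shafarevich's theorem, and Theorem \ref{thm:intro}(a) allows $\theta=\frac12+\frac1\ell+\epsilon$. In case (b), Theorem \ref{thm:intro}(b) allows $\theta=\frac12$ once $c_0$ is small enough.
\end{proof}

\section{Remarks on Possible Improvements}\label{sec:remarks}

One expects that $\delta(K,G)=0$ always, and this would imply Conjecture \ref{conj}. We have proved neither statement, even for solvable groups. Conjecture \ref{conj} for all solvable groups implies the $\ell$-torsion conjecture for solvable extensions \cite{KW}. Already the equality $\delta(\Q,S_3)=0$ would give the conjectured bound for $3$-torsion in class groups of quadratic fields.

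The exponent $1/2$ in Theorem \ref{thm:solvable} is that of the class number bound. The proof shows that it has to be paid only once, however long the chief series of $G$ may be.

By \eqref{eq:abeta}, Conjecture \ref{conj} would allow the term $\sqrt{\beta(G)}$ to be removed from Theorem \ref{thm:intro}(b). This term comes from Lemma \ref{lem:det}. The invariants may occupy the monomials of lowest weight, and the weights fluctuate about their mean on the scale $(\sum w_i^2)^{1/2}$. We do not know how to avoid this loss.

Our bounds are designed to hold uniformly in $G$. Better ones are known for special classes, such as nilpotent groups \cite{alberts} and groups in the regular representation \cite{LOgalois}.

\appendix
\section{Appendix: Data}

The table compares Theorem \ref{thm:intro}(a) with the unconditional exponents computed in \cite{alberts}, for some solvable groups of degree $9$. We omit $\epsilon$. Arguments tailored to a single group may do better than either.

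\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
group & Malle & Alberts \cite{alberts} & Theorem \ref{thm:intro}(a)\\
\hline
9T11 & $1/4$ & $9/8$ & $3/4$\\
9T13 & $1/3$ & $4/3$ & $5/6$\\
9T14 & $1/4$ & $5/4$ & $3/4$\\
9T15 & $1/4$ & $5/4$ & $3/4$\\
9T16 & $1/3$ & $5/3$ & $5/6$\\
9T18 & $1/3$ & $5/2$ & $5/6$\\
\hline
\end{tabular}
\end{center}

\end{document}
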